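\documentclass[11pt,oneside]{report}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}\newcommand{\Gm}{\mathbf G_{\rm m}}
\newcommand{\cO}{\mathcal O}\newcommand{\W}{\mathscr W}\newcommand{\sS}{\mathscr S}
\newcommand{\HH}{{\rm H}}\newcommand{\tH}{\widetilde{\rm H}}\newcommand{\Or}{{\rm O}}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\spe}{sp}\DeclareMathOperator{\Aut}{Aut}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
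\numberwithin{equation}{section}

\title{\textbf{SELMER GROUPS OVER ARBITRARY FUNCTION FIELDS IN THE LARGE $q$ LIMIT}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjectures of Poonen--Rains and Bhargava--Kane--Lenstra--Poonen--Rains on the distribution and average size of $n$-Selmer groups of elliptic curves, in the large $q$ limit, over the function field of any curve over a finite field. The only hypothesis is that $n$ be odd when the characteristic is $2$. Landesman and Feng--Landesman--Rains had treated rational function fields of characteristic prime to $2n$.
\end{abstract}

\tableofcontents

\chapter{Introduction and Main Results}

\section{Introduction}

Poonen and Rains \cite{PR}, and then Bhargava, Kane, Lenstra, Poonen and Rains \cite{BKLPR}, predicted the joint distribution of ranks, Selmer groups and Tate--Shafarevich groups of elliptic curves over any global field. In particular, the average size of $\Sel_n$ should be the sum of the divisors of $n$. Over function fields, explicit parametrizations give bounds for this average when $n=2$ or $3$ (\cite{dJ}, \cite{HLN}, and, in every characteristic, \cite{Ach}).

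For general $n$, Landesman \cite{Lan} obtained the predicted average, and Feng, Landesman and Rains \cite{FLR} the predicted distribution, when the size $q$ of the constant field tends to infinity before the height does. They assume that the base curve is $\PP^1$, that the characteristic $p$ is odd, and that $p\nmid n$. Landesman poses the problem of removing the first assumption, and explains that the second is forced on his method by wild ramification \cite[\S1.1]{Lan}. Without the third, one has to use flat cohomology, which does not form a local system on the whole moduli space and is not computed by lifting to characteristic $0$. The results of \cite{EL} and \cite{LL} allow any base curve, but concern quadratic twist families and $n$ prime to $2p$.

In this paper we remove all three assumptions, leaving aside only the $2$-primary part in characteristic $2$.

\section{Main results}

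Fix a smooth projective geometrically connected curve $C$ of genus $g$ over a finite field of characteristic $p$, and let $\F_q$ range over the finite extensions of that field. The {\em height} of an elliptic curve over $\F_q(C)$ is one twelfth of the degree of its minimal discriminant. We write ${\rm Prob}_{h,q}$ and ${\rm Avg}_{h,q}$ for proportions and averages over the isomorphism classes of height $h$. Call a positive integer {\em admissible} unless it is even and $p=2$.

We recall the model of \cite[\S1]{BKLPR}. Choose independent random Lagrangian summands $Z,Z'$ of the hyperbolic quadratic module $\Z_\ell^{2N}$. Then
\[
(Z\otimes\Q_\ell/\Z_\ell)\cap(Z'\otimes\Q_\ell/\Z_\ell)\simeq(\Q_\ell/\Z_\ell)^r\oplus B
\]
with $B$ finite, and $r$ is $0$ or $1$, each with probability $1/2$. Given $r$, the law of $B$ converges as $N\to\infty$ to a distribution $\mathscr T_{\ell,r}$, which is the one proposed by Delaunay.

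\begin{theorem}\label{maindist}
$($Theorem $\ref{dist})$ Let $\mathscr P$ be a finite set of admissible primes, let $r\in\{0,1\}$, and for $\ell\in\mathscr P$ let $B_\ell$ be a finite abelian $\ell$-group. Then
\[
\lim_{h\to\infty}\limsup_{q\to\infty}\Big|{\rm Prob}_{h,q}\big({\rm rk}\,E=r,\ \Sha(E)[\ell^\infty]\simeq B_\ell\text{ for all }\ell\in\mathscr P\big)-\frac12\prod_{\ell\in\mathscr P}\mathscr T_{\ell,r}(B_\ell)\Big|=0.
\]
\end{theorem}

Almost all $E$ have trivial torsion, so this also determines the distribution of $\Sel_n(E)$ for every admissible $n$. For averages no limit in $h$ is needed.

\begin{theorem}\label{mainavg}
$($Theorem $\ref{avg})$ If $h$ is sufficiently large in terms of $C$, then for every admissible $n$,
\[
{\rm Avg}_{h,q}\,\#\Sel_n(E)=\sum_{m\mid n}m+O_{C,h,n}(q^{-1/2}).
\]
\end{theorem}

When $p\mid n$, the size of $\Sel_n(E)$ is not bounded in terms of $h$ and $n$. Theorem \ref{mainavg} therefore requires control of the curves in every special locus, as well as of the general ones.

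Both results rest on a monodromy computation. For each admissible prime $\ell$ we construct, on a dense open subset of the space of Weierstrass equations, a local system of even unimodular $\Z_\ell$-lattices $V_\ell$ which computes the $\ell$-power Selmer groups. Its rank is $12h+4g-4$ if $\ell\ne p$, and $10h+2g-2$ if $\ell=p$. Let $\Omega(V_\ell)\subset\Or(V_\ell)$ be the image of ${\rm Spin}(V_\ell)(\Z_\ell)$.

\begin{theorem}\label{mainmon}
$($Theorem $\ref{joint})$ If $h$ is sufficiently large in terms of $C$, then for every finite set $\mathscr P$ of admissible primes the geometric monodromy group of $\prod_{\ell\in\mathscr P}V_\ell$ contains $\prod_{\ell\in\mathscr P}\Omega(V_\ell)$. Its image in each $\Or(V_\ell)$ contains a reflection.
\end{theorem}

\begin{remark}
We prove nothing about the limit $h\to\infty$ for fixed $q$, which is the setting of the original conjectures. Nor do we treat $\ell=p=2$. Our method at $\ell=p$ uses ordinary elliptic surfaces, and in characteristic $2$ there are none over a non-ordinary curve.
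\end{remark}

\begin{remark}\label{inputs}
Besides standard facts on elliptic surfaces and quadratic forms, and the Chebotarev theorem over finite fields, we use the following results.
\begin{itemize}
\item[(a)] (\cite{Ebe}; see also \cite{Bea}.) Let $\Lambda$ be an even unimodular lattice, generated by a set $\Delta$ of vectors of square $-2$ which is a single orbit of the group $\Gamma_\Delta$ generated by its reflections. Suppose that the Milnor lattice of $y^2=x^3+t^7$ embeds in $\Lambda$ with its vanishing cycles going into $\Delta$. Then $\Gamma_\Delta$ is the kernel of the real spinor norm, normalized to be trivial on these reflections.
\item[(b)] (\cite{Art}.) A flat proper family of surfaces with rational double points, over an excellent strictly henselian local base, has a simultaneous minimal resolution as an algebraic space after a finite surjective base change.
\item[(c)] (\cite{Mil}.) Let $S$ be a smooth projective surface over an algebraically closed field of characteristic $p$, with all $\HH^i(S,\mu_{p^e})$ finite. Then $\HH^i(S,\mu_{p^e})$ and $\HH^{4-i}(S,\mu_{p^e})$ are canonically dual. For $i=2$ the pairing is symmetric, and pairing with the class of a smooth curve is the degree on that curve.
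\item[(d)] The Brauer group of the minimal regular model of $E$ is $\Sha(E)$ \cite[\S4]{Gro}. If $E$ has analytic rank at most $1$, then its rank equals its analytic rank and $\Sha(E)$ is finite (\cite{KT}, \cite{Qiu}).
\item[(e)] (\cite[\S1]{BO}.) For a projective morphism $f$ of noetherian $\F_p$-schemes, the fppf sheaf ${\rm R}^2f_*\mu_{p^e}$ is an affine group scheme of finite type over each member of some finite stratification of the base.
\item[(f)] (\cite[\S2]{PR}.) In the above model, the limiting law of $\dim(Z/\ell\cap Z'/\ell)$ has generating function $\prod_{i\ge0}(1+\ell^{-i}z)/(1+\ell^{-i})$.
\end{itemize}
\end{remark}

\section{Overview of methods}

Chapter \ref{chlocal} constructs the local systems. Chapter \ref{chell} treats $\ell\ne p$. Over the complex numbers we apply Ebeling's criterion, as Beauville \cite{Bea} does for hypersurfaces; see \cite{dJF} and \cite{Lon} for earlier computations for elliptic surfaces. We then pass to characteristic $p$ by a connectedness argument which makes no use of tameness.

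Chapter \ref{chp} treats $\ell=p$. We prove a Picard--Lefschetz formula in flat cohomology and specialize to quadratic twists of a constant ordinary elliptic curve. There $V_p$ splits into a root lattice and two copies of the $p$-adic Tate module of a Prym variety, one of them dualized. We show that the Prym part has monodromy containing a special linear group, and that the vanishing cycles link it to the root lattice.

Chapter \ref{chsel} deduces the statistics. The comparison between fixed spaces of orthogonal matrices and random Lagrangians comes from \cite{FLR}. We give a short proof valid for all the lattices that we need, using the moment method of \cite{Woo} with the parity constraint exploited in \cite{EL}.

\section{Notation and terminology}

We put $k=\overline{\F}_p$, and we always assume that $h$ is sufficiently large in terms of $C$. Cohomology of $\mu_n$ is fppf cohomology. On an elliptic surface $S\to C$, the zero section is $O$ and a smooth fiber is $F$. We write $\tH^i$ for the kernel of restriction from $S$ to $O\simeq C$; it is a functorial direct summand of $\HH^i$. For an even unimodular $\Z_\ell$-lattice $V$ of rank at least $4$, the determinant and spinor norm identify $\Or(V)/\Omega(V)$ with $\{\pm1\}\times\Z_\ell^\times/\Z_\ell^{\times2}$.

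\chapter{The Local Systems}\label{chlocal}

This chapter introduces the parameter space (\S\ref{secpar}) and supplies the ordinary surfaces that we need (\S\ref{secord}). It then constructs the local systems and relates them to Selmer groups (\S\ref{secsys}).

\section{Weierstrass equations}\label{secpar}

Let $\W\to\Pic^h_C$ be the vector bundle, defined using a Poincar\'e bundle, with fibers
\[
W_\omega=\bigoplus_{i\in\{1,2,3,4,6\}}\HH^0(C,\omega^i).
\]
A point $w$ of $\W$ defines the Weierstrass fibration
\[
X_w:\quad y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6 .
\]
This family is equivariant for the $\Gm$-action in which $a_i$ has weight $i$. Its total space is smooth, as one sees by varying $a_6$.

Call $w$ {\em minimal} if the discriminant is nonzero and the equation is everywhere minimal. Then $X_w$ has only rational double points. Let $S=S_w$ be its minimal resolution and $E_w$ its generic fiber. We recall (see \cite{Shi}) that
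\[
\tH^0(S,\cO)=\tH^1(S,\cO)=0,\qquad \HH^2(S,\cO)=\HH^1(C,\omega^{-1}),\qquad c_2(S)=12h,
\]
that $K_S$ is numerically a multiple of $F$, and that $\Pic(S)/\Pic(C)$ is finitely generated and torsion-free.

Elliptic curves of height $h$ correspond to the orbits of minimal points of $\W(\F_q)$ under changes of variables. The order of the group of such changes is independent of $\omega$. Stabilizers have order at most $24$, and order $2$ on a dense open set. So we may compute our statistics by counting points of $\W$.

\begin{lemma}\label{node}
Over any algebraically closed field, the singular $X_w$ form an irreducible hypersurface $\Sigma$, both in $\W$ and in each $W_\omega$. Outside a closed subset of codimension $2$, a singular $X_w$ has exactly one singular point, a node. Near it the family is \'etale locally
\begin{equation}\label{nodeeq}
z_1z_2=z_3^2+\beta z_3+\gamma,
\end{equation}
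where $\beta,\gamma$ are functions on the base vanishing at $w$, and $d\gamma\ne0$. The same local form holds over a lift of $(C,\omega)$ to the Witt vectors.
\end{lemma}

\begin{proof}
Singular points lie in the total space of $\omega^2\oplus\omega^3$, which is a threefold. A singularity at a given point imposes four independent affine conditions, on the values of $a_3,a_4,a_6$ and the derivative of $a_6$. The incidence variety is therefore irreducible, of dimension one less than the parameter space. Singularity of the projectivized tangent cone is a further nontrivial condition. Two singular points lie on different fibers and impose eight conditions. This proves the first two assertions.

To obtain (\ref{nodeeq}), split off a nondegenerate binary quadratic form, which is possible in every characteristic, and apply Weierstrass preparation. Smoothness of the total space gives $d\gamma\neq0$.
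\end{proof}

\section{Ordinary surfaces}\label{secord}

In this section $p$ is odd. Consider pairs $(\omega,A)$ with $\deg\omega>0$ and $A\in\HH^0(C,\omega^{p-1})$, and let $F_A$ be the operator $\xi\mapsto A\xi^p$ on $\omega^{-1}$. The {\em corank} of the pair is the dimension of the kernel of $F_A$ on $\HH^1(C,\omega^{-1})$. The pair is {\em ordinary} if its corank is zero. Its {\em twist} by a line bundle $L$ and a section $f$ of $L^2$ is $(\omega\otimes L,Af^{(p-1)/2})$.

We call $w\in\W$ ordinary if the pair formed by $\omega$ and the Hasse invariant of $X_w$ is ordinary. This is an open condition, and it says that Frobenius is bijective on $\HH^2(X_w,\cO)$. A quadratic twist of the equation twists the pair.

\begin{lemma}\label{twist}
\begin{itemize}
\item[(i)] If $A(P)\ne0$, then twisting by $\cO(P)$ and the square of its canonical section does not change the corank.
\item[(ii)] Suppose that $A\ne0$ has no zero of order $\ge p$. Then its twist by a general $(L,f)$ of any sufficiently large degree is ordinary.
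\end{itemize}
\end{lemma}

\begin{proof}
(i) The operator acts on the exact sequence
\[
0\to\omega^{-1}|_P\to\HH^1(\omega^{-1}(-P))\to\HH^1(\omega^{-1})\to0,
\]
and it is bijective on the first term.

(ii) Pairs $(L,f)$ with $\deg L=1$ and $f\ne0$, taken up to scalars, form an \'etale cover of ${\rm Sym}^2C$. We show that if the corank is positive, then it drops for some such twist with two general zeros. The hypothesis on $A$ persists, so we can iterate until the corank vanishes. Then (i) and openness give the assertion in all higher degrees.

Let $(\xi_{ij})$ be a cocycle representing a nonzero class $\xi$ in the kernel, and write $A\xi_{ij}^p=x_i-x_j$. Then $\theta=d(x_i/A)$ is a well-defined rational section of $\Omega^1\otimes\omega^{-p}$. If $\theta=0$, then $x_i=Au_i^p$. The hypothesis on $A$ makes the $u_i$ regular, so $\xi_{ij}=u_i-u_j$, a contradiction. Thus $\theta\ne0$.

Choose a nonzero $\eta\in\HH^0(\Omega^1\otimes\omega)$ annihilating the image of $F_A$. Choose a point $P$, with local parameter $z$, at which $A,\theta,\eta$ are regular and nonzero. We may suppose that $P$ lies only in the open set with index $0$. After changing the cocycle by a coboundary we may also suppose that $x_0(P)=0$. This zero is simple, and $\xi$ now lies in the kernel of $F_A$ on $\HH^1(\omega^{-1}(-P))$.

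Deform the twist of (i) over $k[\epsilon]/(\epsilon^2)$ so that the divisor of $f$ is $z^2=\epsilon$. Away from $P$, a square root of $f$ trivializes $L$. So the twisted sheaf agrees with $\omega^{-1}[\epsilon]$ away from $P$, equals $(z-\epsilon/2z)\,\omega^{-1}[\epsilon]$ near $P$, and still carries the operator $F_A$. Since $x_0(1-\epsilon/2z^2)$ is a local section, $F_A(\xi)$ is $\pm\epsilon$ times the class of the principal part $x_0/2z^2$. That class pairs with $\eta$ to give ${\rm Res}_P(x_0\eta/2z^2)\ne0$. The induced map from the kernel to the cokernel is therefore nonzero, and the corank drops for general nearby twists.
\end{proof}

Applying the lemma to quadratic twists of a constant ordinary elliptic curve shows that the ordinary locus of $\W$ is nonempty.

\section{Construction, and relation to Selmer groups}\label{secsys}

For $\ell\ne p$ and $w\notin\Sigma$, let $V_\ell$ be the orthogonal complement of $O$ and $F$ in $\HH^2(X_{\bar w},\Z_\ell(1))$. By the facts recalled in \S\ref{secpar}, it is even and unimodular of rank $12h+4g-4$. These lattices form a local system.

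Now let $p$ be odd. On a reduced scheme of characteristic $p$, let $\nu_e$ be the \'etale sheaf $\Gm/p^e$. Then $\HH^i(\nu_e)=\HH^{i+1}(\mu_{p^e})$, and there is an exact sequence
\begin{equation}\label{kummer}
0\to\Pic/p^e\to\HH^1(\nu_e)\to\Br[p^e]\to0.
\end{equation}
For an ordinary minimal geometric point $w$ and $S=S_w$, put $H(S)=\varprojlim\HH^1(S,\nu_e)$. Let $V_p(S)\subset H(S)$ consist of the classes of degree zero on $O$ and $F$.

\begin{proposition}\label{lisse}
The module $H(S)$ is free of rank $10h+2g$, with $H(S)/p^e=\HH^1(S,\nu_e)$, and $V_p(S)$ is unimodular. If $f:\sS\to B$ is a simultaneous resolution of a family of ordinary minimal Weierstrass fibrations over a perfect scheme, then ${\rm R}^1f_*\nu_e$ is lisse and commutes with perfect base change.
\end{proposition}

\begin{proof}
Let $Z^1$ be the sheaf of closed $1$-forms, $B^i$ that of exact $i$-forms, and ${\rm C}$ the Cartier operator. We use the exact sequence (see \cite{AMi})
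\[
0\to\nu_1\to Z^1\xrightarrow{\ 1-{\rm C}\ }\Omega^1\to0 .
\]
Frobenius is bijective on $\tH^*(S,\cO)$, so $\tH^*(B^1)=0$ and ${\rm C}:\tH^i(Z^1)\to\tH^i(\Omega^1)$ is bijective. Composing its inverse with the map induced by $Z^1\subset\Omega^1$ gives a $p$-linear endomorphism $\varphi$ of $\tH^i(\Omega^1)$. Its group of fixed points is $\tH^i(\nu_1)$.

In degree $0$ the map $\varphi$ is injective, and $\tH^0(\nu_1)=(\Pic S/\Pic C)[p]=0$. Hence $\tH^0(\Omega^1)=0$. Serre duality and Riemann--Roch give $h^2(\Omega^1)=g$ and $h^1(\Omega^1)=10h+2g$.

Serre duality also shows that cup product with the class of $O$ is an isomorphism $\HH^1(C,\cO)\to\HH^2(S,\Omega^1)$. It takes Frobenius to $\varphi$. So the kernel and cokernel of $\varphi$ in degree $2$ both have dimension $a:=h^0(C,B^1)=h^1(C,B^1)$. As $B^2$ is Serre dual to $B^1$, the total dimension of $\HH^*(S,B^2)$ is $2a$. The sequence $0\to Z^1\to\Omega^1\to B^2\to0$ now forces $\varphi$ to be bijective in degree $1$. Thus $\HH^1(S,\nu_1)$ has dimension $10h+2g$.

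All the groups $\HH^i(S,\nu_e)$ are finite. By Remark \ref{inputs}(c), $\HH^2(S,\nu_e)$ is dual to $\HH^0(S,\nu_e)=\Pic(C)[p^e]$. Counting shows that the cohomology sequence of $0\to\nu_e\to\nu_{e+e'}\to\nu_{e'}\to0$ breaks into short exact sequences. This proves the assertions on $H(S)$. Unimodularity follows from Remark \ref{inputs}(c), since $O$ and $F$ span a unimodular sublattice.

In a family the Hodge numbers are constant, so the sheaves ${\rm R}^if_*\Omega^1$ are locally free and commute with base change. The summands of ${\rm R}^if_*\nu_1$ complementary to the cohomology of $C$ are again the kernels of $\varphi-1$. For $i=0,1,2$ they are respectively zero, lisse and constant. Induction on $e$ completes the proof.
\end{proof}

Perfection does not change the \'etale site. So $V_p$ is a local system on the ordinary minimal part of $\W-\Sigma$. Its monodromy is orthogonal, because the pairing on the geometric generic fiber is canonical. Let $U\subset\W-\Sigma$ be the dense open set of points which are minimal and, if $p$ is odd, ordinary.

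\begin{proposition}\label{fixed}
For $w\in U(\F_q)$ and $\ell$ admissible, $E_w(\F_q(C))$ is torsion-free and
\[
\Sel_{\ell^\infty}(E_w)\simeq(V_\ell\otimes\Q_\ell/\Z_\ell)^{\Frob_w},\qquad \Sel_{\ell^e}(E_w)\simeq(V_\ell/\ell^e)^{\Frob_w}.
\]
\end{proposition}

\begin{proof}
Let $S=X_w$ and $K=\F_q(C)$. All fibers are irreducible, so the torsion-free group $\Pic(S)/\Pic(C)$ is $\Z\oplus E_w(K)$. By the Kummer sequence and Remark \ref{inputs}(d), $\varinjlim\tH^2(S,\mu_{\ell^e})$ is an extension of $\Sha(E_w)[\ell^\infty]$ by the divisible group $(\Z\oplus E_w(K))\otimes\Q_\ell/\Z_\ell$. It is therefore isomorphic to $\Q_\ell/\Z_\ell\oplus\Sel_{\ell^\infty}(E_w)$.

On the other hand $\tH^i(S_k,\mu_{\ell^e})=0$ for $i\le1$. So $\tH^2(S,\mu_{\ell^e})$ is the group of Frobenius invariants in $\Z/\ell^e\oplus V_\ell/\ell^e$. Cancelling $\Q_\ell/\Z_\ell$ gives the first isomorphism. The second follows on taking $\ell^e$-torsion, since $E_w(K)$ has no torsion.
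\end{proof}

\chapter{Monodromy Away from the Characteristic}\label{chell}

In this chapter we fix $\omega$ and compute the monodromy over $W_\omega$, first in characteristic $0$ and then in characteristic $p$, including $p=2$.

\section{Characteristic $0$}

\begin{proposition}\label{complex}
Over the complex numbers, let $\Lambda=\langle O,F\rangle^\perp\subset\HH^2(X_w,\Z)$. The monodromy group of $\Lambda$ over $W_\omega-\Sigma$ contains a reflection and the image of ${\rm Spin}(\Lambda)(\Z)$.
\end{proposition}

\begin{proof}
Let $\Delta\subset\Lambda$ be the set of vanishing cycles. By Lemma \ref{node} and Picard--Lefschetz theory, the monodromy group is $\Gamma_\Delta$ and $\Delta$ is a single orbit. We check the other two hypotheses of Remark \ref{inputs}(a).

Take $a_1=\dots=a_4=0$, and let $a_6$ have one zero of order $7$ and otherwise simple zeros. The resulting singularity is $y^2=x^3+t^7$. Its Milnor algebra is spanned by the $t^i$ and $xt^i$ with $i\le5$, so varying $a_4$ and $a_6$ deforms it versally. Its Milnor lattice is unimodular, and therefore embeds in $\Lambda$ as required.

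To prove that $\Delta$ generates $\Lambda$, choose $s\in\HH^0(\omega^6)$ with simple zeros. For general $w$, replace $a_6$ by $a_6+\lambda s$, with $\lambda\in\mathbf A^1$. This line meets $\Sigma$ transversally, at surfaces with one node. Remove from each surface the section $O$ and the fibers over the zeros of $s$. These fibers are smooth and independent of $\lambda$, so we have removed a relative normal crossings divisor.

The remaining total space $Y$ is the total space of $\omega^2\oplus\omega^3$ over the affine curve $\{s\ne0\}$, so $\HH_2(Y)=0$. If $X^\circ$ is a general fiber of $Y\to\mathbf A^1$, then $\HH_3(Y,X^\circ)$ is generated by Lefschetz thimbles. Hence $\HH_2(X^\circ)$ is generated by vanishing cycles. Its image in $\HH_2(X_w)$ is the orthogonal complement of the removed curves, which is $\Lambda$.
\end{proof}

\section{Specialization}

\begin{proposition}\label{ellmon}
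Over $k$, the monodromy group of $\prod_{\ell\ne p}V_\ell$ on $W_\omega-\Sigma$ contains $\prod_{\ell\ne p}\Omega(V_\ell)$. It also contains an element which is a reflection on every $V_\ell$.
\end{proposition}

\begin{proof}
Lift $(C,\omega)$ to the ring $R$ of Witt vectors of $k$, and let $W$ be the corresponding affine space over $R$. Fix $n$ prime to $p$. Let $Y\to W-\Sigma$ be a connected component of the frame torsor of the local system $\prod V_\ell/n$. Its Galois group contains the monodromy group of a complex fiber. By Proposition \ref{complex} and strong approximation for the spin group, it suffices to show that $Y_k$ is connected.

Let $\overline Y$ be the normalization of $W$ in $Y$. We claim that $\overline Y_k$ is smooth outside codimension $2$. By Lemma \ref{node} we need only look above a point where the family has the form (\ref{nodeeq}). Over the double cover $W'=\{\rho^2+\beta\rho+\gamma=0\}$ of the strict localization of $W$, the right side of (\ref{nodeeq}) factors. Blowing up the ideal $(z_1,z_3-\rho)$ gives a simultaneous resolution, so the local system becomes trivial on $W'-\Sigma$. Moreover $W'$ is smooth over $R$, because $d\gamma\ne0$. Thus $\overline Y$ is \'etale locally $W$ or $W'$, which proves the claim.

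The $\Gm$-action lifts to $\overline Y$. Its coordinate ring is therefore a nonnegatively graded domain whose part of degree $0$ is finite over $R$, hence local. So all irreducible components of $\overline Y_k$ pass through a single point. The completed local ring of $\overline Y$ there is a normal domain. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}, the zero locus of $p$ in its spectrum is connected in codimension $1$. If $\overline Y_k$ were reducible, two of its components would meet in codimension $1$, contrary to the claim.
\end{proof}

\chapter{Monodromy at the Characteristic}\label{chp}

Throughout this chapter $p$ is odd and we work over $k$. Let $L$ be an algebraic closure of $k(\W)$, let $S$ be the generic surface over $L$, and put $V=V_p(S)$. Let $\Gamma\subset\Or(V)$ be the image of $\Aut(L/k(\W))$. We find reflections in $\Gamma$ (\S\ref{secvan}), then a special linear group (\S\S\ref{secprym}--\ref{seckum}), and finally all of $\Omega(V)$ (\S\ref{secgen}).

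\section{Vanishing cycles}\label{secvan}

Let $w\in\W$ be an ordinary minimal point, not necessarily closed. Let $R$ be the integral closure in $L$ of a strict henselization of $\cO_{\W,w}$. It is a perfect strictly henselian local ring. By Remark \ref{inputs}(b) there is a simultaneous resolution $\sS$ over $R$. Its closed fiber $S_0$ is the minimal resolution of $X_{\bar w}$, and Proposition \ref{lisse} gives an isomorphism
\[
\spe:V\to V_p(S_0).
\]

\begin{lemma}\label{compare}
If $\spe'$ comes from a second simultaneous resolution $\sS'$, then $\spe'-\spe$ takes values in the $\Z_p$-span of the exceptional curves of $S_0$.
\end{lemma}

\begin{proof}
Both resolutions descend to a noetherian strictly henselian subring of $R$. Dominate it by a discrete valuation ring, and extend the valuation to $L$. We may compute $\spe$ and $\spe'$ over the resulting valuation ring, which is a filtered union of discrete valuation rings.

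The smooth locus $\sS^\circ$ of the Weierstrass model is open in both $\sS$ and $\sS'$. Over each of the discrete valuation rings it is regular with integral closed fiber. So restriction to the generic fiber is bijective on $\Pic$ and injective on $\Br$. By (\ref{kummer}), $\HH^1(\sS^\circ,\nu_e)\to\HH^1(S,\nu_e)$ is injective.

The extensions of a class to $\sS$ and $\sS'$ therefore agree on $\sS^\circ$. In particular, its two specializations agree off the exceptional curves. As $\Br(S_0)$ injects into the Brauer group of any dense open subset, (\ref{kummer}) gives the result.
\end{proof}

\begin{lemma}\label{PL}
Let $w$ be the generic point of $\Sigma$, and suppose that it is ordinary. Let $\Theta\subset S_0$ be the exceptional curve, and put $\delta=\spe^{-1}[\Theta]$. Then the inertia group at $w$ contains an element acting as
\[
s_\delta:x\mapsto x+\deg(\spe(x)|_\Theta)\,\delta .
\]
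Moreover $(\delta,\delta)$ is a unit, $s_\delta$ is the orthogonal reflection in $\delta$, and $\pm\delta$ is independent of the resolution.
\end{lemma}

\begin{proof}
The singularity is $z_1z_2=z_3^2-\pi$, where $\pi$ is a uniformizer at $w$. It has exactly two small resolutions $\sS,\sS'$ over $R$. An element $\sigma$ of inertia with $\sigma\sqrt\pi=-\sqrt\pi$ exchanges them. Hence $\spe'\circ\,\sigma=\spe$.

Let $x\in V/p^e$. Its two extensions are defined, and agree on $\sS^\circ$, over a strictly henselian discrete valuation ring containing $\sqrt\pi$. Restrict them to the two small resolutions $Y,Y'$ of the completed local ring at the node.

The Brauer groups of $Y$ and $Y'$ vanish. Indeed, by Gabber's theorem a Brauer class is represented by an Azumaya algebra. This algebra splits on the closed fiber $\PP^1$. The splitting lifts formally because that fiber is a curve, and it algebraizes by properness.

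So the two extensions come from line bundles. Both $\Pic(Y)$ and $\Pic(Y')$ equal the class group of the singularity, and each is identified with $\Z$ by the degree on the exceptional curve. The two identifications differ by a sign. Therefore $\spe(x)$ and $\spe'(x)$ have opposite degrees on $\Theta$.

By Lemma \ref{compare}, $\spe'(x)=\spe(x)+c[\Theta]$ for some $c$. Since $\Theta^2=-2$, we get $c=\deg(\spe(x)|_\Theta)$. This gives the formula for $\sigma$ and the independence of $\pm\delta$. Finally, $\sigma$ is an involutive isometry of the unimodular lattice $V$ whose $(-1)$-eigenspace is $\Z_p\delta$. The remaining assertions follow.
\end{proof}

Lemma \ref{twist} produces singular ordinary surfaces, so the generic point of $\Sigma$ is indeed ordinary. Let $\Delta\subset V$ be the set of the vectors $\pm\delta$ obtained from all places of $L$ above it. These places are conjugate, and $s_\delta\delta=-\delta$. Hence $\Delta$ is a single $\Gamma$-orbit.

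\begin{proposition}\label{roots}
Let $w$ be any ordinary minimal point, and identify $V$ with $V_p(S_0)$ by $\spe$. Suppose that the root system $\Phi$ of the exceptional curves has discriminant prime to $p$. Then:
\begin{itemize}
\item[(i)] $\Phi\subset\Delta$, the reflections $s_\delta$ for $\delta\in\Phi$ act on $\Phi$ as in the Weyl group, and $\Phi$ spans a unimodular sublattice $D\subset V$ of the same rank as $\Phi$.
\item[(ii)] The decomposition group $\mathscr D$ of $R$ preserves $\Phi$. It permutes the irreducible components of $\Phi$ as it permutes the singular points of $X_{\bar w}$.
\item[(iii)] The action of $\mathscr D$ on $V/D$ is the one induced by the Galois action of $k(w)$ on $V_p(S_0)$.
\end{itemize}
\end{proposition}

\begin{proof}
Each height one prime $\mathfrak p$ of $R$ above $\Sigma$ gives a pair $\pm\delta\in\Delta$. Let $\Delta_R$ be the set of these vectors. It is stable under $\mathscr D$, and $\mathscr D$ contains the inertia groups of all such $\mathfrak p$. The exceptional curve over $\mathfrak p$ specializes to a divisor of square $-2$ on $S_0$, contracted to the specialization of the node. Hence $\Delta_R\subset\Phi$.

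Conversely, let $\Theta\subset S_0$ be an exceptional curve. Descend $\sS$ to a domain $R_0$ finite over the strict henselization. The normal bundle of $\Theta$ has $h^0=0$ and $h^1=1$. So the locus in ${\rm Spec}\,R_0$ over which $\Theta$ deforms is defined by one equation. The deformed curves are still contracted in the Weierstrass models, so this locus lies over $\Sigma$. It therefore contains a height one prime above $\Sigma$, and $[\Theta]\in\Delta_R$.

Lemma \ref{PL} shows that the reflection in $[\Theta]$ is the usual simple reflection on $\Phi$. It follows that $\Delta_R=\Phi$, and this gives (ii). The same lemma shows that the Gram matrix of the simple roots in $V$ is the intersection matrix times a diagonal matrix of units. This completes (i).

An element of $\mathscr D$ carries $\sS$ to another simultaneous resolution, so (iii) follows from Lemma \ref{compare}.
\end{proof}

\section{Monodromy of Prym varieties}\label{secprym}

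Let $\mathscr K$ be the space of pairs $(\omega,f)$ with $\deg\omega=h$ and $f\in\HH^0(\omega^2)$. Let $C_f\to C$ be the double cover defined by $\sqrt f$. Frobenius acts on the anti-invariant part $\HH^1(\omega^{-1})$ of $\HH^1(C_f,\cO)$ as $F_A$, with $A=f^{(p-1)/2}$. By Lemma \ref{twist} it is bijective on a dense open set $\mathscr K^{\rm ord}$. By Artin--Schreier theory,
\[
T^\vee:=\HH^1(C_f,\Z_p)^-
\]
is a local system of rank $b=h+g-1$ on all of $\mathscr K^{\rm ord}$, singular curves included. For smooth $C_f$ its dual is $T=\HH^1(C_f,\Z_p(1))^-$. The following result is due to Achter and Pries \cite{AP} when $C=\PP^1$.

\begin{proposition}\label{prym}
The monodromy group of $T^\vee$ contains $\SL(T^\vee)$.
\end{proposition}

\begin{proof}
Suppose that an ordinary $f$ has one double zero $P$ and otherwise simple zeros. The normalization of $C_f$ is a smooth curve $C_{f_0}$, and there is an exact sequence
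\[
0\to\Z_p\,c\to T^\vee\to\HH^1(C_{f_0},\Z_p)^-\to0,
\]
where $c$ is the class of the loop through the node. Call $c$, and all its monodromy translates, {\em nodal classes}.

Keep $f_0$ fixed, and move a point $\widetilde P$ above $P$ in an open subset of $C_{f_0}$. By Lemma \ref{twist}(i) we stay in $\mathscr K^{\rm ord}$. To lift a torsor $\chi$ from $C_{f_0}$ to $C_f$ is to identify its fibers at $\widetilde P$ and at the conjugate point. For anti-invariant $\chi$, these identifications form the torsor $2\chi$ as $\widetilde P$ varies. Thus the monodromy group contains every transvection $x\mapsto x+\phi(x)c$ with $\phi(c)=0$.

It now suffices to show that the nodal classes span $T^\vee/p$. They then contain a basis, and we obtain all elementary matrices.

Fix a general $\omega$ and a general pencil $\PP^1\subset|\omega^2|$. The pencil defines a simply branched cover $C\to\PP^1$ of degree $2h$. Its singular members are ordinary by Lemma \ref{twist}, and their double zeros are the $4h+2g-2$ ramification points.

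The span of the nodal classes determines a saturated, Frobenius-stable subbundle $\mathscr N$ of the trivial bundle $\HH^1(\omega^{-1})\otimes\cO_{\PP^1}$. Suppose that the quotient $\mathscr Q$ has rank $r>0$. Frobenius gives a generically bijective map
\[
\Frob^*\mathscr Q\to\mathscr Q\otimes\cO((p-1)/2),
\]
so $\deg\mathscr Q\le r/2$. Being globally generated, $\mathscr Q$ then has a trivial summand. Hence some nonzero $\eta\in\HH^0(\Omega^1\otimes\omega)$ annihilates every fiber of $\mathscr N$.

The nodal class at $P$ spans the kernel of $\HH^1(\omega^{-1})\to\HH^1(\omega^{-1}(P))$, so $\eta(P)=0$. Thus $\eta$ has at least $4h+2g-2$ zeros. But $\Omega^1\otimes\omega$ has degree $h+2g-2$, a contradiction.
\end{proof}

\section{Two families of special surfaces}\label{seckum}

\begin{proposition}\label{kum}
There is an orthogonal decomposition $V=D\perp(T\oplus T^\vee)$ with the following properties.
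\begin{itemize}
\item[(i)] $D$ is spanned by a root system $\Phi\subset\Delta$ of type $D_4^{2h}$. The summands $T$ and $T^\vee$ are isotropic and dual to each other.
\item[(ii)] A subgroup of $\Gamma$ preserves $\Phi$, $T$ and $T^\vee$, and induces every permutation of the $2h$ components of $\Phi$.
\item[(iii)] $\Gamma$ contains $\SL(T)$, acting trivially on $D$ and dually on $T^\vee$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix an ordinary elliptic curve $E_0:y^2=x^3+c_2x^2+c_4x+c_6$ over $k$, with $c_2\ne0$. Embed $\mathscr K$ in $\W$ by $a_1=a_3=0$ and $a_{2i}=c_{2i}f^i$. Its generic point $w$ is ordinary and minimal, and $S_0$ has $2h$ fibers of type ${\rm I}_0^*$. We apply Proposition \ref{roots} to $w$. The decomposition group $\mathscr D$ surjects onto the Galois group of $k(w)$. That group induces all permutations of the zeros of $f$, as one sees from a simply branched pencil.

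We identify $D^\perp\simeq V/D=H(S_0)/\langle O,F,D\rangle$. Let $\rho:Y\to S_0$ be the double cover by the blow-up of $C_f\times E_0$ at the fixed points of the diagonal involution. Cup $T$ with a generator of $\HH^1(E_0,\Z_p)$, cup $T^\vee$ with a generator of $\HH^1(E_0,\Z_p(1))$, and apply the norm $\rho_*$. This defines a Galois-equivariant map
\begin{equation}\label{TT}
T\oplus T^\vee\to H(S_0)/\langle O,F,D\rangle .
\end{equation}
On these cup products $\rho^*\rho_*$ is multiplication by $2$. Under ${\rm dlog}:\HH^1(Y,\nu_1)\to\HH^1(Y,\Omega^1)$, the groups $T/p$ and $T^\vee/p$ inject into the two summands
\[
\HH^0(C_f,\Omega^1)\otimes\HH^1(E_0,\cO),\qquad \HH^1(C_f,\cO)\otimes\HH^0(E_0,\Omega^1).
\]
The pullbacks of $O$, $F$ and $D$ have no component in either summand. So (\ref{TT}) is injective modulo $p$. Both sides are free of rank $2b$, so it is an isomorphism. This proves (ii).

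By Proposition \ref{prym}, the image of $\mathscr D$ in ${\rm GL}(T)$ contains $\SL(T)$ as a normal subgroup. The only finite simple quotient of $\SL(T)$ is ${\rm PSL}_b(\F_p)$. The group $\Aut(D_4)$ is solvable, so the only nonabelian composition factor of the image of $\mathscr D$ in $\Aut(\Phi)$ is the alternating group $A_{2h}$. These two simple groups are not isomorphic, since $p$ is odd and $b\ge3$. Goursat's lemma gives (iii).

Finally, the form on $D^\perp$ is unimodular and $\SL(T)$-invariant. As $b\ge3$, this gives the rest of (i).
\end{proof}

\begin{lemma}\label{legendre}
The restriction of the form to the span of $\Delta$ in $V/p$ has rank greater than $8h$.
\end{lemma}

\begin{proof}
Choose a separable map $(s:t):C\to\PP^1$, given by sections of a line bundle $M$ of degree $m$. We may assume that it is unramified over $0,1,\infty$ and over the supersingular values of the Legendre parameter. Consider
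\[
y^2=x(x-f's)(x-f't),\qquad f'=st(s-t)f,
\]
where $\omega=M^2\otimes L'$ and $f\in\HH^0(L'^2)$ is general, with $L'$ general of degree $h-2m$.

Before twisting by $f$, the Hasse invariant is $\pm H(s,t)(st(s-t))^{(p-1)/2}$, where $H$ is Deuring's polynomial. The roots of $H$ are simple and different from $0,1,\infty$. So the surface is ordinary by Lemma \ref{twist}(ii).

It has $3m$ fibers of type ${\rm I}_2^*$ and $2h-4m$ of type ${\rm I}_0^*$. Its root system $D_6^{3m}D_4^{2h-4m}$ has rank $8h+2m$, and its discriminant is a power of $2$. Apply Proposition \ref{roots}(i).
\end{proof}

\section{Generating the orthogonal group}\label{secgen}

We use the decomposition of Proposition \ref{kum}, and denote reduction modulo $p$ by a bar. We call the spans of the components of $\Phi$ {\em blocks}.

\begin{lemma}\label{mixed}
There is $\delta=d+t+t^*\in\Delta$, with $d\in D$, $t\in T$ and $t^*\in T^\vee$, such that $\bar d\ne0$ and $\bar t+\bar t^*\ne0$.
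\end{lemma}

\begin{proof}
Suppose not. Join two elements of $\bar\Delta$ by an edge when they are not orthogonal. Each connected component of this graph lies in $\bar D$ or in $\bar D^\perp$. Since $\Gamma$ is transitive on $\Delta$, the spans of the components all have the same dimension.

A component in $\bar D$ contains all the roots of some block. By Proposition \ref{kum}(ii), either all blocks belong to one component, or no two do. So the common dimension is $8h$ or $4$.

By Lemma \ref{legendre}, some element $\bar t+\bar t^*$ of $\bar\Delta$ lies in $\bar D^\perp$. Its norm is nonzero, so $(\bar t,\bar t^*)\ne0$. Its $\SL(T)$-orbit contains $\bar t+\bar t^*+v$ for all $v\in\bar T$ orthogonal to $\bar t^*$, and for all $v\in\bar T^\vee$ orthogonal to $\bar t$. These vectors are all adjacent to it. The span of its component therefore has dimension $2b-1$ or $2b$. This is absurd, since $4<2b-1$ and $2b<8h$.
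\end{proof}

\begin{proposition}\label{pmon}
The group $\Gamma$ contains $\Omega(V)$.
\end{proposition}

\begin{proof}
For an isotropic vector $u$ and $v\in u^\perp$, consider the Eichler transformation
\[
E(u,v):x\mapsto x+(x,u)v-(x,v)u-\tfrac12(v,v)(x,u)u .
\]
It is additive in $v$, and $\sigma E(u,v)\sigma^{-1}=E(\sigma u,\sigma v)$. Since $\Gamma$ is closed,
\[
M_u=\{v\in u^\perp: E(u,v)\in\Gamma\}
\]
is a $\Z_p$-submodule. It contains $u$ and is stable under the stabilizer of $u$ in $\Gamma$.

Take $\delta=d+t+t^*$ as in Lemma \ref{mixed}. Exchanging $T$ and $T^\vee$ if necessary, assume that $\bar t\ne0$. As $b\ge3$, we may choose $u\in T$ with $(u,t^*)=0$ and with $\bar u,\bar t$ linearly independent. We show that $M_u$ is all of
\[
u^\perp=D\oplus T\oplus(T^\vee\cap u^\perp).
\]

For $v\in T^\vee\cap u^\perp$ we have $E(u,v)\in\SL(T)$, so $v\in M_u$. Choose such a $v$ with $(v,t)$ a unit. The reflection $s_\delta$ fixes $u$, and $s_\delta v-v$ is a unit multiple of $\delta$. Hence $\delta\in M_u$.

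Choose $\alpha\in\Phi$ with $(\alpha,d)$ a unit. In the same way, $s_\alpha\delta-\delta$ is a unit multiple of $\alpha$, so $\alpha\in M_u$. The stabilizer of $u$ is transitive on $\Phi$. Indeed, it contains the Weyl group, and the elements in Proposition \ref{kum}(ii) can be corrected by $\SL(T)$ so as to fix $u$. Hence $D\subset M_u$.

It follows that $t=\delta-d-t^*\in M_u$. The orbit of $t$ under the stabilizer of $u$ in $\SL(T)$ spans $T/\Z_pu$. So $M_u=u^\perp$. By conjugation the same holds for every primitive $u\in T$.

The form on $\bar D\oplus\bar T$ has rank $8h$. By Lemma \ref{legendre}, there are therefore $\delta'\in\Delta$ and a primitive $u\in T$ with $(\delta',u)$ a unit. Put $u'=s_{\delta'}u$. Then $(u,u')$ is a unit and $M_{u'}=u'^\perp$. The Eichler transformations attached to the two vectors of a hyperbolic pair generate $\Omega(V)$ \cite[Ch.\,III]{Bae}.
\end{proof}

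\begin{theorem}\label{joint}
Theorem $\ref{mainmon}$ holds.
\end{theorem}

\begin{proof}
In view of Propositions \ref{ellmon} and \ref{pmon} and Lemma \ref{PL}, it remains to separate $p$ from the other primes when $p$ is odd. The groups $\Omega(V_\ell)$ are topologically perfect. The only nonabelian composition factor of $\Or(V_\ell)$ is ${\rm P}\Omega(V_\ell/\ell)$, and these simple groups are not isomorphic for different $\ell$. Goursat's lemma completes the proof.
\end{proof}

\chapter{Statistics of Selmer Groups}\label{chsel}

We first find the limiting law of the fixed module of a random orthogonal transformation. We then prove Theorem \ref{maindist}. In the last section we bound the exceptional loci and prove Theorem \ref{mainavg}.

\section{Fixed modules of orthogonal transformations}

Fix a prime $\ell$ and integers $e\ge1$ and $r\in\{0,1\}$. For a finite $\Z/\ell^e$-module $X$, put $m(X)=\dim X[\ell]$. Let $M_j=\prod_{i=1}^j(1+\ell^i)$.

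\begin{lemma}\label{moments}
Let $X_N$ be random finite $\Z/\ell^e$-modules with $m(X_N)\equiv r\pmod2$. Suppose that $\mathbf E\,\#\Hom(H,X_N)$ converges for each finite module $H$, with limit $M_j$ when $H=(\Z/\ell)^j$. Then $X_N$ converges in law, and the limit is determined by $r$ and these moments.
\end{lemma}

\begin{proof}
The laws are tight. Since $\#\Hom(H,X)^2=\#\Hom(H^2,X)$, any limit of a subsequence has the limiting moments. It remains to prove uniqueness.

Put $u_i=\#X[\ell^i]$; the moments are the expectations of the monomials in $u_1,\dots,u_e$. Fix a module $B$ with $m(B)\equiv r$, and set
\[
\phi(z)=\prod_{\substack{m\ge0,\ m\equiv r\ (2)\\ m\ne m(B)}}(1-z/\ell^m)=\sum_jc_jz^j .
\]
Then $c_j=O(\ell^{-j(j-1)})$. Only finitely many modules have $m(X)=m(B)$. So, among modules of the given parity, the indicator function of $B$ is $\phi(u_1)P(u_2,\dots,u_e)$ for some polynomial $P$. As $u_i\le u_1^e$ and $M_j=O(\ell^{j(j+1)/2})$, we may take expectations term by term.
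\end{proof}

\begin{proposition}\label{random}
Let $V$ be an even unimodular $\Z_\ell$-lattice of even rank $N$. Let $\sigma$ be Haar-random in a coset of $\Omega(V)$ of determinant $(-1)^r$, and put $X=(V/\ell^e)^\sigma$. As $N\to\infty$, uniformly in $V$ and the coset, $X$ converges in law to $(\Z/\ell^e)^r\oplus B[\ell^e]$, where $B$ has law $\mathscr T_{\ell,r}$. If $N\ge6$, then $\mathbf E\,\#X=1+\ell+\dots+\ell^e$.
\end{proposition}

\begin{proof}
The parity of $m(X)$ is the Dickson invariant of $\sigma$, which is $r$.

Let $H$ be a module with $j$ generators, and assume that $N\ge2j+4$. The image of a map $H\to V/\ell^e$ lies in the reduction of a unimodular sublattice of rank at most $2j$. The orthogonal group of its complement surjects onto $\Or(V)/\Omega(V)$. So $\Omega(V)$ and $\Or(V)$ have the same orbits on $\Hom(H,V/\ell^e)$. By Burnside's lemma, $\mathbf E\,\#\Hom(H,X)$ is the number of these orbits, whatever the coset.

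By Witt's theorem, vectors of order $\ell^i$ form $\ell^i$ orbits, indexed by the values of the quadratic form on primitive vectors of $V/\ell^i$. This proves the last assertion. For $H=(\Z/\ell)^j$, the orbits correspond to quotients of $H$ equipped with a quadratic form, and their number is
\[
\sum_i\binom ji_{\!\ell}\,\ell^{i(i+1)/2}=M_j .
\]
These moments bound all the others. Applying Lemma \ref{moments} along subsequences, we may replace the coset by the set of all elements of determinant $(-1)^r$.

Sending $\sigma$ to its graph is an open immersion of smooth $\Z_\ell$-schemes, from $\Or(V)$ to the scheme of Lagrangians in the hyperbolic module $V\perp V(-1)$. It carries residue discs to residue discs and preserves their normalized measures. The fixed module of $\sigma$ is the intersection of the graph with the diagonal. The stabilizer of the diagonal is transitive on the residue discs with a given value of $m$. So, conditionally on $m(X)$, the law of $X$ is exactly that of the model of \cite{BKLPR} in rank $2N$.

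It remains to compare the laws of $m$. The generating function in Remark \ref{inputs}(f) equals $M_j$ at $z=\ell^j$ and vanishes at $z=-\ell^j$. So each of its two halves of fixed parity, after normalization, has moments $M_j$. Lemma \ref{moments} with $e=1$ finishes the proof.
\end{proof}

\section{The distribution}

\begin{theorem}\label{dist}
Theorem $\ref{maindist}$ holds.
\end{theorem}

\begin{proof}
Fix $h$, and let $\mathscr P'\supset\mathscr P$ be a finite set of admissible primes containing some $\ell_0\ne p$. Points outside $U$ account for a proportion $O(q^{-1})$ of the curves. By the Chebotarev theorem, at each finite level the elements $\Frob_w$, for $w\in U(\F_q)$, are equidistributed in a coset of the geometric monodromy group of $\prod_{\mathscr P'}V_\ell$, with error $O(q^{-1/2})$. By Theorem \ref{mainmon} this coset is a union of cosets of $\prod\Omega(V_\ell)$. Half of them have each determinant on $V_{\ell_0}$.

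The analytic rank of $E_w$ is the multiplicity of the eigenvalue $1$ of $\Frob_w$ on $V_{\ell_0}$. The elements of $\Or(V_{\ell_0})$ with multiplicity at least $2$ form a closed set of measure zero. So, by Remark \ref{inputs}(d), a proportion tending to $1$ of the curves have finite $\Sha$ and rank $0$ or $1$.

For these curves, Proposition \ref{fixed} shows that $\Frob_w$ has determinant $(-1)^{{\rm rk}\,E_w}$ on every $V_\ell$. Hence, for large $q$, the determinants on the various $V_\ell$ agree on each of the cosets that occur.

Choose $e$ with $\ell^{e-1}B_\ell=0$ for all $\ell\in\mathscr P$. For the same curves, the event in the theorem holds if and only if the common determinant is $(-1)^r$ and
\[
(V_\ell/\ell^e)^{\Frob_w}\simeq(\Z/\ell^e)^r\oplus B_\ell\qquad\text{for all }\ell\in\mathscr P.
\]
On a coset of $\prod\Omega(V_\ell)$ these conditions are independent. Now let $h\to\infty$ and apply Proposition \ref{random}.
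\end{proof}

\section{The average}

Fix an admissible $n$, and let $p^e$ be its $p$-part. For any $w\in\W$, let $\widehat E_w$ be the formal group over $C$ obtained by completing $X_w$ along $O$. Its Lie algebra is $\omega^{-1}$, which has no global sections. So, by the criterion of \cite{AMa},
\[
\Psi_w=\HH^1(C,\widehat E_w)
\]
is a smooth formal group of dimension $h+g-1$, and these groups form a family over $\W$. For minimal $w$, the Leray spectral sequence identifies $\Psi_w$ with the formal Brauer group of $X_w$. This is also the formal Brauer group of $S_w$, since the singularities are rational.

Put $d(w)=\dim\Psi_w[p^e]$. This function is upper semicontinuous. Indeed, a complete local algebra has dimension at least $j$ exactly when its Hilbert--Samuel function dominates that of a power series ring in $j$ variables, and each of these inequalities is a closed condition.

\begin{lemma}\label{bound}
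For minimal $w\in\W(\F_q)$ we have $\#\Sel_n(E_w)=O_{C,h,n}(q^{d(w)})$.
\end{lemma}

\begin{proof}
The prime-to-$p$ part is bounded by the Grothendieck--Ogg--Shafarevich formula, as the conductor has degree at most $12h$. The rank of $E_w$ is also bounded. By Remark \ref{inputs}(d) and the Kummer sequence, it suffices to bound $\tH^2(S_w,\mu_{p^e})$.

Let $G_w$ be the summand of ${\rm R}^2f_*\mu_{p^e}$ complementary to the cohomology of $C$, where $f$ is the structure map of $S_w$. Stratify the minimal locus so that, after finite radicial base change, the $S_w$ form smooth projective families. Remark \ref{inputs}(e) shows that $G_w$ is an affine algebraic group with boundedly many components.

The corresponding summands in degrees $0$ and $1$ vanish. Hence $G_w(A)=\tH^2(S_{w,A},\mu_{p^e})$ for every $\F_q$-algebra $A$. Taking $A$ to be an Artin local $k$-algebra, the Kummer sequence identifies the formal completion of $G_w$ with $\Psi_w[p^e]$. So $\dim G_w=d(w)$, and taking $A=\F_q$ gives the bound.
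\end{proof}

\begin{lemma}\label{codim}
For $j\ge1$, the locus $Z_j=\{w\in\W:d(w)\ge j\}$ has codimension greater than $j$.
\end{lemma}

\begin{proof}
We may assume that $e>0$, so that $p$ is odd, and that $j\le h+g-1$. Embed $\mathscr K$ in $\W$, this time as the subbundle of equations $y^2=x^2(x+f)$. Every component of $Z_j$ is $\Gm$-stable. It therefore meets the zero section, and hence $\mathscr K$. Since $\W$ is smooth, it suffices to show that $Z_j\cap\mathscr K$ has codimension greater than $j$ in $\mathscr K$.

For such an equation, the smooth locus of $X_w\to C$ is the group scheme $({\rm Res}_{C_f/C}\Gm)/\Gm$. So $\Psi_w$ is the formal completion of $\Pic^0(C_f)/\Pic^0(C)$.

Suppose that $f\ne0$ has zeros of orders $m_i$. Then $d(w)$ is at most the unipotent rank of $\Pic^0(C_f)$, which is $\sum\lfloor(m_i-1)/2\rfloor$. Up to scalars, the pairs $(\omega,f)$ with $f\ne0$ form a finite \'etale cover of ${\rm Sym}^{2h}C$. Those with the given multiplicities therefore have codimension $\sum(m_i-1)\ge2d(w)$.

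The remaining locus $f=0$ has codimension $2h+1-g$, which exceeds $h+g-1$.
\end{proof}

\begin{theorem}\label{avg}
Theorem $\ref{mainavg}$ holds.
\end{theorem}

\begin{proof}
By Lemmas \ref{bound} and \ref{codim}, the sum of $\#\Sel_n(E_w)$ over the minimal points of $\W(\F_q)$ outside $U$ is $O(q^{\dim\W-1})$.

On $U$ we apply Proposition \ref{fixed}, Theorem \ref{mainmon} and the Chebotarev theorem. Up to $O(q^{-1/2})$, the average is the mean of $\prod_{\ell^a\parallel n}\#(V_\ell/\ell^a)^{\sigma}$ over a union of cosets of $\prod_{\ell\mid n}\Omega(V_\ell)$. By Proposition \ref{random}, the mean over each coset is
\[
\prod_{\ell^a\parallel n}(1+\ell+\dots+\ell^a)=\sum_{m\mid n}m.\qedhere
\]
\end{proof}

\end{document}
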